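\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\oL}{\mathbb{L}}
\newcommand{\oP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\Qp}{\overline{\Q}_p}
\newcommand{\Fp}{\overline{\F}_p}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
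\newcommand{\sX}{\mathcal{X}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Mot}{\operatorname{Mot}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Motives, class numbers, and the Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over a number field or a function field, the Grothendieck ring of Chow motives with rational coefficients is not generated by the classes of varieties and the inverse of the Lefschetz motive. For these fields, this gives a negative answer to a question going back to Grothendieck. In particular, Jacobians do not generate the Grothendieck group of abelian varieties up to isogeny. We also obtain an abelian variety over $\Q$ whose $L$-function is not a product of integral powers of shifted Hasse--Weil zeta functions.
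\par
The obstruction is a signed sum of Frobenius slopes at a ramified place. For the cohomology of any variety, however bad its reduction, this sum is divisible by the class number of an imaginary quadratic field.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Grothendieck ring $K_0(\Var_k)$ of a field $k$ is generated by the isomorphism classes of $k$-varieties, with the relations $[X]=[Z]+[X\setminus Z]$ for $Z$ closed in $X$. Let $\Mot_k$ be the category of Chow motives over $k$ with rational coefficients, and let $\oL$ stand both for the class of the affine line and for that of the Lefschetz motive. There is a ring homomorphism
$$\chi:K_0(\Var_k)[\oL^{-1}]\longrightarrow K_0(\Mot_k)$$
which sends a smooth projective variety to its motive; see \cite{GS1,Bit} in characteristic zero and \cite{GS2,Bon2} in general. It commutes with field extensions, and the $\ell$-adic realisation of $\chi(X)$ is the alternating sum of the compactly supported cohomology groups of $X$. We call the elements of its image {\em virtual varieties}.
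\par
Motives are obtained from varieties by splitting projectors, whereas virtual varieties are obtained by cutting and pasting. This paper is about whether the second operation can replace the first, i.e.\ whether $\chi$ is surjective. The problem goes back to Grothendieck's letter to Serre of 16 August 1964 \cite{Corr}, in which both rings appear. Taking $k$ algebraically closed for definiteness, he asked how far the map between them is from being bijective. As a first case, he asked whether Jacobians generate the Grothendieck group of abelian varieties up to isogeny. Both questions make sense over any field. Over $\Q$, surjectivity would imply that every motivic $L$-function can be written in terms of zeta functions, and hence in terms of point counts.
\par
The map on $K_0(\Var_k)$ is known not to be injective (cf.\ \cite{Poo}). If $\oL$ is not inverted, there is also an easy obstruction to reaching all effective motives over $\Q$. Namely, the weight zero part of the class of a variety is a virtual permutation representation, and some rational representations of finite groups are not of this form \cite[\S13.1]{Ser}. That argument is lost once $\oL$ is inverted, and it says nothing about abelian varieties. As far as we know, no field was known for which $\chi$ is not surjective. Concerning Jacobians, Chai and Oort \cite{CO}, Tsimerman \cite{Tsi}, and Masser and Zannier \cite{MZ} have studied and constructed abelian varieties over $\overline{\Q}$ which are not isogenous to a Jacobian. These results do not exclude an isogeny $B\times J\sim J^\prime$, with $J$ and $J^\prime$ products of Jacobians.
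\par
By a {\em function field} we mean a finitely generated transcendental extension of an arbitrary field. For an abelian variety $B$, we denote by $h^1(B)$ the degree one summand of its motive \cite{DM}. We prove the following.

\begin{theorem*}
Let $k$ be a number field or a function field.
\begin{enumerate}
\item There is an abelian variety $B$ over $k$ such that $[h^1(B)]$ is not a virtual variety. Moreover, given an integer $N\geq1$ and motives $M_1,\dots,M_r$, one can choose $B$ so that $N[h^1(B)]$ lies outside the subgroup generated by the virtual varieties and the $[M_i]$. Thus the cokernel of $\chi$ is neither finitely generated nor of finite exponent.
\item If $k$ is finitely generated over its prime field and $\ell\neq\operatorname{char}k$ is a prime, then $B$ can be chosen so that the same holds after $\ell$-adic realisation, in the Grothendieck group of representations of the absolute Galois group of $k$.
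\end{enumerate}
\end{theorem*}

The theorem applies, for example, to $\Q$, $\F_p(x)$, and $\C(x)$. It follows that Jacobians do not generate the Grothendieck group of abelian varieties over any of these fields (Corollary \ref{jacobians}). Part (2) gives the statement about $L$-functions in the abstract (Corollary \ref{zeta}).
\par
The obstruction is local. Let $m>3$ be a prime congruent to $3$ modulo $4$, and let $h$ be the class number of $\Q(\sqrt{-m})$. Given a Galois representation of a suitable local field, we consider the subspaces on which inertia acts by the $m-1$ tame characters of order $m$. We add up the $p$-adic slopes of Frobenius on these subspaces, with signs given by the Legendre symbol, and call the result $\nu$. The main step is Theorem \ref{divisible}, which says that $\nu$ is divisible by $h$ for the total cohomology of any variety. On the other hand, $\nu=\pm1$ for the first cohomology of a ramified twist of a suitable abelian variety with complex multiplication by $\Q(\mu_m)$. The smallest useful value is $m=23$, for which $h=3$.
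\par
Theorem \ref{divisible} rests on two known techniques. The first consists in using de Jong's equivariant alterations to replace a variety over a local field by varieties over the residue field with a finite group action. It was developed by Ochiai \cite{Och}, Vidal \cite{Vid}, and Zheng \cite{Zhe} in order to prove independence of $\ell$. The second is Laumon's product formula \cite{Lau}, which expresses determinants of cohomology through Gauss sums. Saito \cite{Sai} has given such expressions for tame sheaves on varieties with a normal crossing compactification. We cannot assume that such a compactification exists, and instead push everything forward to $\Gm$, as in Loeser's work on determinants of Mellin transforms \cite{Loe}. The class number then comes from Stickelberger's theorem and Dirichlet's formula. A related phenomenon is known in topology: Ewing \cite{Ew} showed that the characters of prime order automorphisms of Riemann surfaces span a lattice whose index is a relative class number.

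\vspace{3mm}

\textbf{The remaining fields.}
The invariant $\nu$ needs ramification. We therefore do not decide whether $\chi$ is surjective over finite fields or over algebraically closed fields, the latter being the setting of Grothendieck's letter.

\vspace{3mm}

\textbf{Plan of the paper.}
We define $\nu$ in \S\ref{slopes}. In \S\ref{reduction} we pass from local fields to finite fields, and in \S\ref{determinants} we prove the divisibility theorem. The abelian varieties which violate it are constructed in \S\ref{twists}. The main theorem and its consequences are proved in \S\ref{global}.

\begin{remark}
A variety is a separated scheme of finite type over a field, and local fields are non-archimedean with finite residue field. We write $G_k=\Aut(\bar k/k)$, and $R(G_k)$ for the Grothendieck group of continuous finite-dimensional $\Ql$-representations of $G_k$. We set
$$H_c(X)=\sum_i(-1)^i\bigl[H^i_c(X_{\bar k},\Ql)\bigr].$$
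Groups act on cohomology by transport of structure, and Frobenius elements are geometric.
\end{remark}

\section{Slopes of tame characters\label{slopes}}

Let $m>3$ be a prime with $m\equiv3\bmod4$, let $\epsilon$ be the Legendre symbol modulo $m$, and let $h$ be the class number of $\Q(\sqrt{-m})$. Sums over $a$ will always run over $(\Z/m)^\times$. We have $\epsilon(-1)=-1$, and Dirichlet's class number formula reads
\begin{equation}\sum_a\epsilon(a)\langle a/m\rangle=-h,\label{Dirichlet}\end{equation}
where $\langle\,\cdot\,\rangle\in[0,1)$ denotes the fractional part.
\par
Let $p$ be a prime different from $m$ and from $\ell$. We fix an isomorphism of fields $\Ql\simeq\Qp$. For each power $q$ of $p$ it gives a $p$-adic valuation $v_q$ on $\Ql$, normalised by $v_q(q)=1$. It also gives the Teichm\"uller character $\omega:\Fp^\times\to\Ql^\times$, where $\Fp$ is the residue field of $\Qp$. We view finite fields of characteristic $p$ as subfields of $\Fp$. If $K$ is a local field of residue characteristic $p$, we identify the residue field of $\bar K$ with $\Fp$.

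\subsection{Gauss sums}
For $x\in\Z_{(p)}/\Z$ put
$$b(x)=\frac1f\sum_{i=0}^{f-1}\langle p^ix\rangle,$$
where $f\geq1$ is any integer such that $p^fx=x$. Let $\psi$ be a nontrivial additive character of $\F_q$, and suppose that $(q-1)x=0$. Stickelberger's theorem \cite[\S6.2]{Was} states that
\begin{equation}v_q\Bigl(\sum_{w\in\F_q^\times}\omega(w)^{-(q-1)\langle x\rangle}\psi(w)\Bigr)=b(x).\label{Stickelberger}\end{equation}
This includes $x=0$, where the sum equals $-1$.

\begin{lemma}\label{sums}
\begin{itemize}
\item[(i)] If $d\geq1$ is prime to $p$ and $y\in\Z_{(p)}/\Z$, then
$$\sum_{dx=0}b(x+y)=b(dy)+\frac{d-1}{2}.$$
\item[(ii)] If $\epsilon(p)=1$, then $\sum_a\epsilon(a)b(da/m)=-\epsilon(d)h$ for every $d\in\Z$.
\end{itemize}
\end{lemma}
\begin{proof}
The identity in (i) is the usual distribution relation if $b$ is replaced by $\langle\,\cdot\,\rangle$. It passes to $b$ because multiplication by $p$ permutes the $d$-torsion points. In (ii) both sides vanish if $m$ divides $d$. Otherwise \eqref{Dirichlet} gives $\sum_a\epsilon(a)\langle p^ida/m\rangle=-\epsilon(p^id)h=-\epsilon(d)h$ for every $i$.
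\end{proof}

\subsection{The invariant $\nu$}
\begin{definition}
A finite field $\F_q$ of characteristic $p$ is {\em admissible} if $q\equiv1\bmod m$ and $\epsilon(p)=1$. A local field is admissible if its residue field is.
\end{definition}

Let $\F_q$ be admissible, with Frobenius $F$, and let $V$ be a representation of $\mu_m\times G_{\F_q}$, where $\mu_m\subset\F_q^\times$ is the group of $m$-th roots of unity. Denote by $V_a$ the subspace on which $\mu_m$ acts by $\omega^a$, and set
\begin{equation}s_a(V)=v_q\bigl(\det(F\,|\,V_a)\bigr),\qquad\nu(V)=\sum_a\epsilon(a)s_a(V).\label{nu}\end{equation}
These rational numbers are additive in $V$. They do not change if $\F_q$ is replaced by a finite extension.

\begin{example}\label{Fermat}
Let $C$ be the smooth projective model of $y^m=u(1-u)$, with $\mu_m$ acting on $y$. The spaces $H^1(C)_a$ are lines. Up to sign, $F$ acts on them by the Jacobi sums $g(\eta)^2/g(\eta^2)$, where $g$ is the Gauss sum and $\eta$ runs over the characters of order $m$. Lemma \ref{sums}(ii) gives $\nu(H^1(C))=\pm(2-\epsilon(2))h$.
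\end{example}

Now let $K$ be an admissible local field with residue field $\F_q$, uniformiser $\varpi$, and inertia group $I$. The action of $I$ on $\varpi^{1/m}$ defines a surjection $\theta_0:I\to\mu_m$. Put $\theta=\omega\circ\theta_0$. This character is invariant under conjugation by $G_K$, since $q\equiv1\bmod m$.

\begin{definition}
Let $V$ be a representation of $G_K$. By Grothendieck's monodromy theorem, $I$ acts on the semisimplification of $V$ through a finite quotient. Let $V_a$ be the subspace of the semisimplification on which $I$ acts by $\theta^a$. We define $s_a(V)$ and $\nu(V)$ by \eqref{nu}, with $F\in G_K$ any lift of Frobenius.
\end{definition}

Another choice of $F$ multiplies the determinants by roots of unity. We therefore have a well-defined homomorphism $\nu:R(G_K)\to\Q$.

\begin{remark}\label{small}
A continuous homomorphism $G_K\to{\rm GL}_n(\Q_\ell)$ can be conjugated into ${\rm GL}_n(\Z_\ell)$. If $m$ does not divide $\ell\cdot|{\rm GL}_n(\F_\ell)|$, then the image of $I$ has no quotient of order $m$. Hence $\nu$ vanishes on such a representation.
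\end{remark}

\section{From local fields to finite fields\label{reduction}}

In this section $K$ is any local field of residue characteristic $p$. We shall need both mixed and equal characteristic, even for the case $k=\Q$ of the main theorem.

\begin{definition}
A {\em $G_K$-variety} is a quasi-projective $\Fp$-variety $Y$ with a semilinear action of $G_K$, subject to the following condition. For some finite extension $K^\prime/K$ with residue field $\kappa^\prime$, one has $Y=Y^\prime\otimes_{\kappa^\prime}\Fp$, with $G_{K^\prime}$ acting through the second factor.
\end{definition}

Such a $Y$ has a class $H_c(Y)\in R(G_K)$. The inertia group acts on $Y$ through a finite group of $\Fp$-automorphisms.
\par
We shall use the following equivariant form of de Jong's theorem (\cite[\S5]{dJ}; see \cite[\S4.4]{Vid} and \cite[\S4]{Zhe}). Let $X$ be an integral and geometrically irreducible projective $K$-variety. Then there exist
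\begin{itemize}
\item[(i)] a finite normal extension $K^\prime/K$ and a finite group $G$ with a surjection onto $\Aut(K^\prime/K)$;
\item[(ii)] an integral, projective, strictly semistable $\sO_{K^\prime}$-scheme $\sX$ with a compatible action of $G$;
\item[(iii)] a $G$-invariant alteration $\sX_{K^\prime}\to X$ such that the function field of $\sX_{K^\prime}/G$ is purely inseparable over that of $X$.
\end{itemize}
The next statement is implicit in the proofs of independence of $\ell$ in \cite{Och,Vid,Zhe}.

\begin{proposition}\label{nearby}
For every $K$-variety $X$, the class $H_c(X)\in R(G_K)$ is an integral linear combination of classes $H_c(Y)(n)$, where $Y$ is a $G_K$-variety and $n\in\Z$.
\end{proposition}
\begin{proof}
We argue by induction on $\dim X$, for all $K$ at once. By additivity and the inductive hypothesis, we may assume that $X$ is integral, and we may replace it by a birational variety. Let $K_1$ be the separable closure of $K$ in the function field of $X$. After shrinking, $X$ is a $K_1$-variety, and its class in $R(G_K)$ is induced from its class in $R(G_{K_1})$. If $Y$ is a $G_{K_1}$-variety, then the class induced from $H_c(Y)$ is that of the $G_K$-variety $G_K\times^{G_{K_1}}Y$. Hence we may assume that $X$ is geometrically irreducible and projective.
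\par
Choose $K^\prime$, $G$, and $\sX$ as above, and let $G_0$ be the kernel of $G\to\Aut(K^\prime/K)$. The morphism $\sX_{K^\prime}/G\to X$ is a universal homeomorphism over a dense open subset, so it suffices to treat $\sX_{K^\prime}/G$. The group
$$\tilde G=G\times_{\Aut(K^\prime/K)}G_K$$
is an extension of $G_K$ by $G_0$, and it acts on $\sX\otimes_{\sO_{K^\prime}}\sO_{\bar K}$. Let $\bar X$ and $Y$ be the generic and the special fibre of this scheme. Then
$$H_c(\sX_{K^\prime}/G)=H_c(\bar X)^{G_0}.$$
\par
Let $D_j$ be the irreducible components of $Y$. The sheaves of nearby cycles are given by \cite[\S3]{Ill}:
$$R^1\Psi\,\Ql=\Coker\Bigl((\Ql)_Y\to\bigoplus_j(\Ql)_{D_j}\Bigr)(-1),\qquad R^i\Psi\,\Ql=\Lambda^iR^1\Psi\,\Ql.$$
These isomorphisms are canonical, and hence $\tilde G$-equivariant. Let $Y_d\subset Y$ be the locus of points lying on exactly $d$ components, and let $\tilde Y_d\to Y_d$ be the covering which parametrises the orderings of these components. It is a $\tilde G$-equivariant torsor under the symmetric group $\Sigma_d$. The restriction of $(R^i\Psi\,\Ql)(i)$ to $Y_d$ is associated with this torsor and with the $i$-th exterior power of the standard representation of $\Sigma_d$.
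\par
Every representation of a symmetric group is an integral combination of permutation representations. The spectral sequence of nearby cycles therefore shows that, as a virtual representation of $\tilde G$, the class $H_c(\bar X)$ is an integral combination of the classes $H_c(\tilde Y_d/H)(-i)$, where $H$ is a subgroup of $\Sigma_d$. Taking $G_0$-invariants replaces $\tilde Y_d/H$ by $\tilde Y_d/(H\times G_0)$, which is a $G_K$-variety.
\end{proof}

\begin{corollary}\label{rational}
Let $X$ be a $K$-variety or a $G_K$-variety. The multiplicity in $H_c(X)$ of a tame character of $I$ of finite order depends only on its order.
\end{corollary}
\begin{proof}
Tate twists are unramified, so it is enough to consider a $G_K$-variety. The trace on $H_c$ of an automorphism of finite order is an integer \cite[Proposition 3.3]{DL}. Thus $H_c(X)$ is a virtual representation of a finite quotient of $I$ with a rational character, and Galois conjugate characters occur in it with equal multiplicity. Since the tame quotient of $I$ is procyclic, any two tame characters of the same order are Galois conjugate.
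\end{proof}

\section{Determinants of Frobenius and the class number\label{determinants}}

\subsection{Local constants}
Let $u$ be the coordinate on $\Gm\subset\oP^1$ over $\F_q$. For a constructible complex $\sF$ of $\Ql$-sheaves on $\oP^1$ and a closed point $z$, let $\varepsilon_z(\sF)$ be the local constant defined by $\psi$ and the form $du/u$ \cite[\S3.1]{Lau}. Let $K_z$ be the local field at $z$. We need the following facts.
\begin{itemize}
\item[(E1)] The product formula \cite[Th\'eor\`eme 3.2.1.1]{Lau}:
$$\det\bigl(-F\,|\,R\Gamma(\oP^1_{\Fp},\sF)\bigr)^{-1}=q^{\rank\sF}\prod_z\varepsilon_z(\sF).$$
\item[(E2)] If $\sL$ has rank one and is lisse at $z$, then $\varepsilon_z(\sF\otimes\sL)/\varepsilon_z(\sF)$ is an integral power of the Frobenius eigenvalue of $\sL$ at $z$ \cite[\S3.1.5]{Lau}.
\item[(E3)] Let $z\in\{0,\infty\}$, and suppose that the stalk of $\sF$ at $z$ is zero. Then $\varepsilon_z(\sF)=\varepsilon^0(V_z)$, where $V_z\in R(G_{K_z})$ is the class of the generic stalk and $\varepsilon^0:R(G_{K_z})\to\Ql^\times$ is Deligne's modified constant, which is a homomorphism. Since $du/u$ has a simple pole at $z$, every tame character $\eta$ of $K_z^\times$, ramified or not, satisfies \cite[\S5]{Del}
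$$\varepsilon^0(\eta)=\pm q^{-1}\sum_{w\in\F_q^\times}\eta(w)^{-1}\psi(w).$$
\item[(E4)] If wild inertia fixes no nonzero vector of an irreducible representation $W$, then there is a $\gamma\in K_z^\times$ such that $\varepsilon^0(W\otimes\eta)=\eta(\gamma)\,\varepsilon^0(W)$ for all tame characters $\eta$ \cite[Th\'eor\`eme 4.6]{DH}.
\end{itemize}
The right-hand side in (E3) depends only on the restriction of $\eta$ to the units. This is the reason for choosing $du/u$: we shall not need to know the Frobenius eigenvalues at $0$ and $\infty$.

\begin{proposition}\label{finite}
Let $Y$ be a quasi-projective variety with an action of $\mu_m$ over an admissible finite field. There exist $c\in\Q$ and integers $e_d$, $d\in\Z$, almost all zero, such that
\begin{equation}s_a\bigl(H_c(Y)\bigr)=c+\sum_de_d\,b(da/m)\quad\text{for all }a\in(\Z/m)^\times.\label{shape}\end{equation}
Consequently, $\nu(H_c(Y))\in h\Z$.
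\end{proposition}
\begin{proof}
The last statement follows from \eqref{shape}, Lemma \ref{sums}(ii), and $\sum_a\epsilon(a)=0$.
\par
The left-hand side of \eqref{shape} is additive for invariant stratifications. It vanishes for the fixed locus, and the action on the complement is free because $m$ is prime. By Kummer theory, after a further stratification we may assume that $Y$ is the covering $y^m=g$ of a variety $U$, for some morphism $g:U\to\Gm$. Put $\sK=Rg_!\Ql$, and let $j:\Gm\to\oP^1$ be the inclusion. The projection formula gives
$$R\Gamma_c(Y_{\Fp},\Ql)_a=R\Gamma\bigl(\oP^1_{\Fp},j_!(\sK\otimes\sL^{\otimes a})\bigr),$$
where $\sL$ is a Kummer sheaf of order $m$. We apply (E1) to $j_!(\sK\otimes\sL^{\otimes a})$ and determine how the valuation of each factor depends on $a$. The rank does not depend on $a$. By (E2), the factors at the points of $\Gm$ change only by roots of unity.
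\par
Let $z\in\{0,\infty\}$, and let $V_z\in R(G_{K_z})$ be the class of the generic stalk of $\sK$. By base change, $V_z=H_c(U_z)$, where $U_z$ is the fibre of $g$ over the field $K_z$. An irreducible constituent of $V_z$ is either tame or has no nonzero vector fixed by wild inertia. After extending $\F_q$, we may assume that all the tame constituents have dimension one. By (E4), the contribution of the other constituents changes with $a$ only by roots of unity.
\par
Attach to a tame character $\eta$ of $K_z^\times$ the element $x\in\frac1{q-1}\Z/\Z$ such that $\eta$ restricts to $\omega^{(q-1)\langle x\rangle}$ on $\F_q^\times$. The order of $x$ is the order of the corresponding character of inertia. Let $n(x)\in\Z$ be the total multiplicity in $V_z$ of the tame characters with parameter $x$. The character of $\sL$ at $z$ has parameter $\delta/m$ for some integer $\delta$. According to (E3) and \eqref{Stickelberger}, the valuation of the factor at $z$ equals
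$$\sum_xn(x)\,b(x+\delta a/m),$$
up to a summand independent of $a$.
\par
Corollary \ref{rational}, applied to $U_z$, shows that $n(x)$ depends only on the order of $x$. By M\"obius inversion, $n$ is an integral combination of the characteristic functions of the subgroups $\{x;\,dx=0\}$, where $d$ divides $q-1$. By Lemma \ref{sums}(i), such a subgroup contributes $b(d\delta a/m)+(d-1)/2$. This proves \eqref{shape}.
\end{proof}

\subsection{The divisibility theorem}
\begin{theorem}\label{divisible}
Let $X$ be a variety over an admissible local field $K$. Then $\nu\bigl(H_c(X)(n)\bigr)\in h\Z$ for every $n\in\Z$.
\end{theorem}
\begin{proof}
In view of Proposition \ref{nearby}, we may replace $X$ by a $G_K$-variety $Y$. The Tate twist changes $s_a$ by $-n\dim H_c(Y)_a$. This virtual dimension is independent of $a$ by Corollary \ref{rational}, so the twist does not change $\nu$. We may therefore take $n=0$.
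\par
Let $Z$ be the quotient of $Y$ by the finite group of automorphisms induced by $\Ker\theta_0\subset I$. It carries an action of $I/\Ker\theta_0=\mu_m$, and the $\theta^a$-part of $H^i_c(Y)$ is the $\omega^a$-part of $H^i_c(Z)$. Let $F\in G_K$ be a lift of Frobenius. If $r$ is sufficiently divisible, then $Z$ and its $\mu_m$-action have a model over $\F_{q^r}$ whose Frobenius acts on cohomology as $F^r$. Since $v_{q^r}(\det F^r)=v_q(\det F)$, we have $\nu(H_c(Y))=\nu(H_c(Z))$. The result now follows from Proposition \ref{finite}.
\end{proof}

\section{Twists of abelian varieties with complex multiplication\label{twists}}

Let $\Phi\subset(\Z/m)^\times$ contain exactly one element of each pair $\{a,-a\}$. The two elements of a pair have opposite Legendre symbols, and the number $(m-1)/2$ of pairs is odd. We can therefore choose $\Phi$ so that
\begin{equation}\sum_{a\in\Phi}\epsilon(a)=1.\label{Phi}\end{equation}

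\begin{example}\label{23}
Let $m=23$, so that $h=3$. For the set $\{1,\dots,11\}$, which is a CM type of the Jacobian of the curve in Example \ref{Fermat}, the sum of the Legendre symbols is $3$. Replacing $9$ by $14$ gives a set which satisfies \eqref{Phi}.
\end{example}

By the theory of complex multiplication, there is an abelian variety $A$ of dimension $(m-1)/2$ over a number field $E$, with an action of the ring of integers of $\Q(\mu_m)$, such that $\mu_m$ acts on its Lie algebra by the characters $\zeta\mapsto\zeta^a$, $a\in\Phi$. After enlarging $E$, we may assume that $E$ is Galois over $\Q$, that it contains $\mu_m$, and that $A$ extends to an abelian scheme over $\sO_E$ \cite{ST}.

\begin{lemma}\label{CM}
Let $\sO_E\to\F_q$ be a homomorphism to an admissible finite field. Then $\nu\bigl(H^1(A_{\F_q})\bigr)=\pm1$.
\end{lemma}
\begin{proof}
Choose an embedding $E\to\Qp$ which induces the given homomorphism. Let $\tau_a:\Q(\mu_m)\to\Qp$ be the embedding which restricts to $\omega^a$ on $\mu_m$. The CM type of $A$ is then $\{\tau_a;\,a\in\Phi\}$. The Frobenius endomorphism of $A_{\F_q}$ is an element $\pi$ of $\Q(\mu_m)$. The space $H^1(A_{\F_q})$ is a sum of lines, one for each $a$, on which $\Q(\mu_m)$ acts by pull-back through $\tau_a$. On the $a$-th line $F$ acts by $\tau_a(\pi)$.
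\par
Let $D\subset(\Z/m)^\times$ be the subgroup generated by $p$. The embeddings which induce the same $p$-adic place as $\tau_a$ are indexed by $aD$. The Shimura--Taniyama formula \cite[Lemme 5]{Tate} thus reads
$$v_q\bigl(\tau_a(\pi)\bigr)=\frac{|\Phi\cap aD|}{|D|}.$$
Since $\epsilon$ is trivial on $D$, we obtain $\sum_a\epsilon(a)v_q(\tau_a(\pi))=\sum_{a\in\Phi}\epsilon(a)=1$. Passing from pull-back to transport of structure replaces $a$ by $-a$, which only changes the sign.
\end{proof}

Let $L$ be an $\sO_E$-algebra in which $m$ is invertible, and let $t\in L^\times$. We denote by $A^t$ the twist of $A_L$ by the $\mu_m$-torsor $y^m=t$.

\begin{lemma}\label{twist}
Let $K$ be an admissible local field with a homomorphism $\sO_E\to\sO_K$, and let $t\in K^\times$. Then $\nu\bigl(H^1(A^t)\bigr)=\pm\epsilon(\ord_Kt)$.
\end{lemma}
\begin{proof}
Put $e=\ord_Kt$. The representation $H^1(A_K)$ is unramified, and it is the first cohomology of the special fibre. The representation $H^1(A^t)$ is obtained from it by twisting the $\omega^a$-line by $(\omega\circ\kappa_t)^{\pm a}$, where $\kappa_t:G_K\to\mu_m$ is the Kummer character of $t$ and the sign does not depend on $a$. Thus inertia acts on this line by $\theta^{\pm ea}$, while the eigenvalue of Frobenius is multiplied by a root of unity. If $m$ divides $e$, then inertia acts trivially and $\nu=0$. Otherwise $\nu$ is $\epsilon(\pm e)$ times the number computed in Lemma \ref{CM}.
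\end{proof}

We now descend these twists to an arbitrary field $k$ by Weil restriction. The parameter is chosen so that only one of the conjugate factors is ramified at a given place.
\par
If $\operatorname{char}k=0$, put $E_0=E$, and let $\alpha\in\sO_E$ be a primitive element of $E$. If $\operatorname{char}k=p\neq m$, let $E_0$ be the residue field of a prime of $E$ above $p$, and let $\alpha$ generate $E_0$ over $\F_p$. In both cases $E_0$ is Galois over the prime field and contains $\mu_m$. Let $P$ be the minimal polynomial of $\alpha$, and put $L=k\otimes E_0=k[T]/(P)$.

\begin{definition}
For $x\in k$ with $P(x)\neq0$, the element $x-\alpha$ is invertible in $L$, and we set
$$B_x=\Res_{L/k}\bigl(A^{x-\alpha}\bigr).$$
Since $L$ is \'etale over $k$, this is an abelian variety over $k$.
\end{definition}

\begin{proposition}\label{Bx}
Let $k$ be a subfield of a local field $K$ of residue characteristic $p\neq\ell$, and let $x\in k\cap\sO_K$ with $P(x)\neq 0$. Suppose that
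\begin{itemize}
\item[(i)] $\epsilon(p)=1$, and $P$ is separable modulo $p$;
\item[(ii)] $0<\ord_KP(x)<m$.
\end{itemize}
Then $K$ is admissible, and the restriction of $H^1(B_x)$ to $G_K$ has $\nu=\pm1$.
\end{proposition}
\begin{proof}
The reduction of $x$ is a simple root of $P$, so $P$ has a root in $K$ by Hensel's lemma. Hence $E_0$ embeds in $K$. It follows that $K$ is admissible and that $P$ splits in $\sO_K$, with roots $\alpha_1,\dots,\alpha_n$ which are distinct in the residue field. Over $K$, the variety $B_x$ is the product of the twists $A^{x-\alpha_i}$, formed with respect to the embeddings $\alpha\mapsto\alpha_i$. Exactly one of the elements $x-\alpha_i$ is not a unit, and its valuation is $\ord_KP(x)$. By Lemma \ref{twist}, the corresponding factor contributes $\pm1$ to $\nu$, and the others contribute $0$.
\end{proof}

\section{Number fields and function fields\label{global}}

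\subsection{Proof of the main theorem}
Let $k$, $N$, and $M_1,\dots,M_r$ be given, and fix $\ell\neq\operatorname{char}k$. If $k$ is a function field, we write it as a finite extension of $k_0(x)$, with $x$ transcendental over a subfield $k_0$. Let $n$ bound the dimensions of the $\Q_\ell$-realisations of the $M_i$. We choose a prime $m\equiv3\bmod4$ such that
\begin{itemize}
\item[(a)] the class number $h$ of $\Q(\sqrt{-m})$ is greater than $N$;
\item[(b)] $m$ does not divide $\ell\cdot|{\rm GL}_n(\F_\ell)|$;
\item[(c)] $m>[k:k_0(x)]$, if $k$ is a function field;
\item[(d)] $m\equiv-1\bmod8p$, if $\operatorname{char}k=p>0$.
\end{itemize}
This is possible because $h\to\infty$ as $m\to\infty$, by Heilbronn's theorem. By quadratic reciprocity, (d) implies $\epsilon(p)=1$. Let $E$ and $P$ be as in \S\ref{twists}.
\par
Suppose first that $k$ is a number field. Choose a prime $p\neq\ell$ which splits completely in $E$, is unramified in $k$, and does not divide the discriminant of $P$. Then $p\equiv1\bmod m$, and there is an integer $x$ such that $p$ divides $P(x)$ exactly once. Put $B=B_x$. The completion $K$ of $k$ at a place above $p$ satisfies the assumptions of Proposition \ref{Bx}. Assume that there is a relation
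\begin{equation}N[h^1(B)]=\sum_ie_i\,\chi(X_i)\,\oL^{n_i}+\sum_jf_j[M_j],\qquad e_i,n_i,f_j\in\Z,\label{relation}\end{equation}
either in $K_0(\Mot_k)$ or only after realisation in $R(G_k)$. We restrict its realisation to $G_K$ and apply $\nu$. The left-hand side gives $\pm N$. The first sum gives a multiple of $h$ by Theorem \ref{divisible}, and the second sum gives $0$ by (b) and Remark \ref{small}. This contradicts (a).
\par
Now let $k$ be a function field, and put $B=B_x$, where $x$ is the chosen transcendental element. A relation \eqref{relation} in $K_0(\Mot_k)$ involves finitely many varieties, cycles, and rational equivalences. It therefore holds over a finitely generated subfield $k^\prime$ of $k$. Choose a basis of $k$ over $k_0(x)$ containing $1$. Let $k_0^\prime\subset k_0$ be a finitely generated subfield such that $k_0^\prime(x)$ contains the structure constants of this basis and the coordinates of a finite set of generators of $k^\prime$. We replace $k^\prime$ by the $k_0^\prime(x)$-span of the basis. Then (c) gives
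$$[k^\prime:k_0^\prime(x)]<m.$$
If $k$ itself is finitely generated, we take $k_0^\prime=k_0$ and $k^\prime=k$, and we only assume that \eqref{relation} holds in $R(G_k)$.
\par
If $\operatorname{char}k=0$, choose a prime $p\equiv1\bmod m$ which is different from $\ell$ and does not divide the discriminant of $P$. Otherwise let $p=\operatorname{char}k$. Local fields have infinite transcendence degree over their prime fields. Hence $k_0^\prime$ embeds in a local field $K_0$ of residue characteristic $p$, which we may take to contain a root $\alpha$ of $P$. The set of uniformisers of $K_0$ is uncountable, so one of them, say $\varpi$, is transcendental over $k_0^\prime(\alpha)$. We embed $k_0^\prime(x)$ in $K_0$ by
$$x\longmapsto\alpha+\varpi.$$
Then $P(x)$ is a uniformiser of $K_0$. This embedding extends to an embedding of $k^\prime$ in an extension $K$ of $K_0$ of degree less than $m$. Thus $0<\ord_KP(x)<m$, and Proposition \ref{Bx} applies to $k^\prime\subset K$. Applying $\nu$ to the realisation of \eqref{relation} over $k^\prime$, we again find that $h$ divides $N$, which contradicts (a).
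\par
This proves that $N[h^1(B)]$ lies outside the given subgroup, in the setting of (1) and of (2). Taking $N=1$ shows that the cokernel of $\chi$ is not finitely generated, and taking $r=0$ shows that no positive integer annihilates it.\qed

\begin{example}
Over $\C(x)$ the Weil restriction can be omitted. Let $A$ be the $11$-dimensional abelian variety obtained from Example \ref{23}. Then $[h^1(A^x)]$ is not a virtual variety. Indeed, in the above argument we can take $k_0^\prime\supset E$, send $x$ to $\varpi$, and use Lemma \ref{twist} in place of Proposition \ref{Bx}.
\end{example}

\subsection{Jacobians, zeta functions, and mixed motives}
\begin{corollary}\label{jacobians}
Let $k$ be a number field or a function field. There is an abelian variety $B$ over $k$ such that $B\times J$ is not isogenous to $J^\prime$ for any products $J,J^\prime$ of Jacobians of smooth projective curves over $k$. The curves need not be geometrically connected.
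\end{corollary}
\begin{proof}
The class $[h^1(B)]$ is additive in $B$ and invariant under isogenies. If $C$ is a smooth projective curve with Jacobian $J$, then $[h^1(J)]=\chi(C)-(1+\oL)\chi(\pi_0(C))$ is a virtual variety. Hence any $B$ given by part (1) of the main theorem has the required property.
\end{proof}

\begin{corollary}\label{zeta}
There is an abelian variety $B$ over $\Q$ for which no identity
$$L(B,s)=\prod_{i=1}^r\zeta(X_i,s-n_i)^{e_i},\qquad e_i,n_i\in\Z,$$
holds with schemes $X_i$ of finite type over $\Z$, even if finitely many Euler factors are ignored.
\end{corollary}
\begin{proof}
Take $B$ as in part (2) of the main theorem. By stratifying, we may assume that the $X_i$ are separated. Compare the coefficients of $p^{-s}$ in such an identity. The trace formula shows that $[H^1(B)]$ and $\sum_ie_iH_c(X_{i,\Q})(-n_i)$ have the same Frobenius trace at almost all primes $p$. By Chebotarev's theorem they are equal in $R(G_\Q)$, which is a contradiction.
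\end{proof}

\begin{corollary}
Let $k$ be a number field or a function field of characteristic zero. In Voevodsky's category $DM_{\rm gm}(k,\Q)$, the triangulated subcategory generated by the Tate twists of motives of smooth varieties is not closed under direct summands. More precisely, it does not contain the motive $h^1(B)$ of the main theorem. In particular, no shift or Tate twist of $h^1(B)$ is the motive, or the reduced motive, of a smooth variety.
\end{corollary}
\begin{proof}
The embedding of Chow motives into $DM_{\rm gm}(k,\Q)$ induces an isomorphism of Grothendieck groups \cite{Bon1}. By resolution of singularities and the Gysin triangle, the subcategory in question is generated by Tate twists of motives of smooth projective varieties. The class of each of its objects is therefore a virtual variety, whereas the class of the summand $h^1(B)$ of the motive of $B$ is not.
\end{proof}

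\begin{remark}
Rational equivalence entered the proof only through the $\ell$-adic realisation. The main theorem therefore holds for motives modulo any adequate equivalence which is at least as fine as $\ell$-adic homological equivalence and whose relations descend to finitely generated subfields. This includes algebraic and homological equivalence. We make no claim about numerical equivalence.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bit} F. Bittner, {\em The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. 140 (2004), 1011--1032.

\bibitem{Bon1} M. V. Bondarko, {\em Differential graded motives: weight complex, weight filtrations and spectral sequences for realizations; Voevodsky versus Hanamura}, J. Inst. Math. Jussieu 8 (2009), 39--97.

\bibitem{Bon2} M. V. Bondarko, {\em $\Z[1/p]$-motivic resolution of singularities}, Compos. Math. 147 (2011), 1434--1446.

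\bibitem{CO} C.-L. Chai and F. Oort, {\em Abelian varieties isogenous to a Jacobian}, Ann. of Math. 176 (2012), 589--635.

\bibitem{Corr} P. Colmez and J.-P. Serre (eds.), {\em Correspondance Grothendieck--Serre}, Documents Math\'ematiques 2, Soc. Math. France, 2001.

\bibitem{Del} P. Deligne, {\em Les constantes des \'equations fonctionnelles des fonctions $L$}, in: Modular functions of one variable II, Lecture Notes in Math. 349, Springer, 1973, 501--597.

\bibitem{DH} P. Deligne and G. Henniart, {\em Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$}, Invent. Math. 64 (1981), 89--118.

\bibitem{DL} P. Deligne and G. Lusztig, {\em Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976), 103--161.

\bibitem{DM} C. Deninger and J. Murre, {\em Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991), 201--219.

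\bibitem{Ew} J. Ewing, {\em Automorphisms of surfaces and class numbers: an illustration of the $G$-index theorem}, in: Topological topics, London Math. Soc. Lecture Note Ser. 86, 1983, 120--127.

\bibitem{GS1} H. Gillet and C. Soul\'e, {\em Descent, motives and $K$-theory}, J. Reine Angew. Math. 478 (1996), 127--176.

\bibitem{GS2} H. Gillet and C. Soul\'e, {\em Motivic weight complexes for arithmetic varieties}, J. Algebra 322 (2009), 3088--3141.

\bibitem{Ill} L. Illusie, {\em Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994), 9--57.

\bibitem{dJ} A. J. de Jong, {\em Families of curves and alterations}, Ann. Inst. Fourier 47 (1997), 599--621.

\bibitem{Lau} G. Laumon, {\em Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987), 131--210.

\bibitem{Loe} F. Loeser, {\em Faisceaux pervers, transformation de Mellin et d\'eterminants}, M\'em. Soc. Math. Fr. 66 (1996).

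\bibitem{MZ} D. Masser and U. Zannier, {\em Abelian varieties isogenous to no Jacobian}, Ann. of Math. 191 (2020), 635--674.

\bibitem{Och} T. Ochiai, {\em $l$-independence of the trace of monodromy}, Math. Ann. 315 (1999), 321--340.

\bibitem{Poo} B. Poonen, {\em The Grothendieck ring of varieties is not a domain}, Math. Res. Lett. 9 (2002), 493--497.

\bibitem{Sai} T. Saito, {\em $\varepsilon$-factor of a tamely ramified sheaf on a variety}, Invent. Math. 113 (1993), 389--417.

\bibitem{Ser} J.-P. Serre, {\em Linear representations of finite groups}, Graduate Texts in Math. 42, Springer, 1977.

\bibitem{ST} J.-P. Serre and J. Tate, {\em Good reduction of abelian varieties}, Ann. of Math. 88 (1968), 492--517.

\bibitem{Tate} J. Tate, {\em Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T. Honda)}, S\'eminaire Bourbaki 1968/69, Exp. 352.

\bibitem{Tsi} J. Tsimerman, {\em The existence of an abelian variety over $\overline{\Q}$ isogenous to no Jacobian}, Ann. of Math. 176 (2012), 637--650.

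\bibitem{Vid} I. Vidal, {\em Th\'eorie de Brauer et conducteur de Swan}, J. Algebraic Geom. 13 (2004), 349--391.

\bibitem{Was} L. C. Washington, {\em Introduction to cyclotomic fields}, 2nd ed., Graduate Texts in Math. 83, Springer, 1997.

\bibitem{Zhe} W. Zheng, {\em Sur l'ind\'ependance de $l$ en cohomologie $l$-adique sur les corps locaux}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 291--334.

\end{thebibliography}

\end{document}
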